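\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\gv}{\mathbf{g}}
\newcommand{\lv}{\mathbf{l}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\nnu}{{\boldsymbol\nu}}
\newcommand{\ttau}{{\boldsymbol\tau}}
\newcommand{\xxi}{{\boldsymbol\xi}}
\newcommand{\po}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
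\newcommand{\Sh}{\mathcal{S}}
\newcommand{\Wl}{\partial\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\TS}{\overset{\frown}{TS}}
\newcommand{\THa}{\overset{\frown}{TH}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Dynamic Selection of the Weak Transonic Shock]
{Dynamic Selection of the Weak Transonic Shock Past a Wedge for the Full Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A uniform supersonic flow past a wedge whose angle is less than the critical angle admits two steady attached shocks, and Prandtl conjectured that only the weak one is stable. We prove this selection, on finite time intervals, for the transonic shocks of the two-dimensional unsteady full Euler equations, with no restriction on the adiabatic exponent, the incoming Mach number, or the distance to the critical angle. Every weak transonic shock persists under all small Gevrey disturbances of the incoming flow, and the response is bounded by a multiple of the disturbance. For every strong shock, there is an arbitrarily small Gevrey entropy spot for which no attached solution of the same regularity exists on any time interval. Moreover, the amplification of this spot is unbounded even among all bounded weak solutions with an attached Lipschitz front. To prove this, we straighten the particle paths and reduce the linearized problem to a Riemann--Hilbert problem in a strip that does not depend on the frequency. This gives polynomial resolvent bounds for both shocks and an explicit causal constraint on the data for the strong shock. The solutions near the weak shock, which are only required to be H\"older continuous in space, are constructed by a Newton iteration in shrinking sectors of complex time.
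\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the dynamic stability of the transonic shocks attached to a wedge in a supersonic stream. The flow obeys the two-dimensional unsteady full Euler equations:
\begin{equation}\label{Euler}
\left\{\begin{aligned}
&\po_t\rho+\nabla\cdot(\rho\uu)=0,\\
&\po_t(\rho\uu)+\nabla\cdot(\rho\uu\otimes\uu)+\nabla p=0,\\
&\po_t\Big(\frac12\rho|\uu|^2+\frac{p}{\gamma-1}\Big)
+\nabla\cdot\Big(\big(\frac12\rho|\uu|^2+\frac{\gamma p}{\gamma-1}\big)\uu\Big)=0,
\end{aligned}\right.
\end{equation}
with density $\rho$, velocity $\uu=(u_1,u_2)$, pressure $p$, and adiabatic exponent $\gamma>1$. The entropy $S$, the temperature $\theta$, and the sonic speed $c$ are given by
\[
p=\kappa_0\rho^\gamma e^{S/c_v},\qquad c_v\theta=\frac{p}{(\gamma-1)\rho},\qquad c^2=\frac{\gamma p}{\rho},
\]
where $\kappa_0$ and $c_v$ are positive constants. We take $U=(p,\uu,S)$ as the unknown and abbreviate \eqref{Euler} as $\nabla_{t,\xx}\cdot\FF(U)=0$.

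For a wedge angle below the critical angle, the shock polar gives two steady oblique shocks, and both satisfy the entropy condition. Denote by $H$, $T$, and $S$ the normal, critical, and sonic points of the polar. The open arc $\THa$ consists of the strong shocks, which are all transonic, and the open arc $\TS$ consists of the weak transonic shocks. Prandtl \cite{Prandtl} conjectured that the weak shock is the physical one. Courant--Friedrichs \cite[\S123]{CF} pointed out that the instability of the strong shock had often been asserted but never convincingly proved, and von Neumann \cite{Neumann} raised the same issue. We refer to Chen \cite{ChenSurvey} for the history.

The two-dimensional steady theory does not make the selection. The stability of transonic shocks under steady perturbations was studied by S.~Chen--Fang \cite{ChenFang}, Fang \cite{Fang}, and Yin--Zhou \cite{YinZhou}. For the full Euler equations, Chen--Chen--Feldman established it, with decay rates, on arc $\TS$ in \cite{CCF1} and on both arcs in \cite{CCF2}. For steady potential flow in three dimensions, Li--Xu--Yin \cite{LXY} found the problem for the strong shock to be overdetermined. Recent steady results for potential flow include those of Lai \cite{Lai} on sonic shocks and Elling \cite{Elling} on bow shocks.

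For unsteady potential flow, Elling--Liu \cite{EL} and Bae--Chen--Feldman \cite{BCF} constructed self-similar solutions that tend to the weak shock, and Fang--Xiang--Xiao \cite{FXX} proved the local persistence of a normal shock meeting a wall. For system \eqref{Euler}, Majda's theory \cite{Majda} covers shock-fronts that stay away from walls, and the known results on attached shocks concern the linearized equations. The closest to ours is due to Teshukov \cite{Teshukov}, who found that the linearized problem for regular reflection is well-posed for the weak reflected shock but not for the strong one. The linearized wedge problem was analyzed by Blokhin--Tkachev--Baldan \cite{BTB} for the strong shock and by Blokhin--Tkachev \cite{BT} for the weak supersonic shock. To our knowledge, no nonlinear result for \eqref{Euler} has been available on either transonic arc.

Our objective is to make the selection for the nonlinear system \eqref{Euler} on the whole of both arcs. We send a small disturbance towards the steady shock from upstream and prove the following:
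\begin{enumerate}
\item[(a)] On $\TS$, for any given time interval and any small Gevrey disturbance, there is a solution with an attached shock whose distance to the steady flow is at most a multiple of the size of the disturbance (Theorem \ref{thm-weak}).
\item[(b)] On $\THa$, there is an arbitrarily small disturbance, belonging to every Gevrey class, for which no such solution exists on any time interval. The linear bound in (a) fails even among all bounded weak solutions with an attached Lipschitz front (Theorem \ref{thm-strong}).
\end{enumerate}

The problem is a hyperbolic free boundary problem in a domain with a corner, and two of its difficulties are absent in potential flow. First, a moving shock emits vorticity, so that the acoustic field satisfies a boundary condition of second order on the front. Second, the singularity at the vertex is carried by the particles along the entire wedge. The corner exponent tends to zero at the critical angle, so the velocity and the entropy can only be expected to be H\"older continuous across the streamlines near the wedge. The usual theory of quasilinear hyperbolic systems requires Lipschitz solutions.

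We first label the particles by the height at which they cross the shock, which is an unsteady counterpart of the Lagrangian coordinates in \cite{CCF1}. In these coordinates, the system can be written without any transversal derivative of the rough variables. We then test the linearized problem against plane waves and obtain a functional equation of the type introduced by Malyuzhinets \cite{Mal} in diffraction theory. This is a Riemann--Hilbert problem in a strip that does not depend on the frequency, and its index changes exactly at $T$. It yields polynomial resolvent bounds on both arcs, as well as an explicit constraint on $\THa$. For real frequencies, the second-order boundary condition can be integrated into a nonlocal oblique condition that obeys a comparison principle, and this gives the solvability.

The resolvent bounds lose derivatives. For the strong shock this loss is removed by interpolation. For the weak shock, we show that the bounds extend to complex coefficients and then construct a parametrix by freezing the coefficients, in the spirit of Bronshtein's theory \cite{Bron} of weakly hyperbolic equations. Only the H\"older continuity of the coefficients is needed for this step.

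In \S2 we formulate the problem and state the theorems. In \S3 we fix the free boundary and reduce the linearized system to an acoustic problem. The functional equation is derived in \S4, and the linear theory is completed in \S5. We prove the instability of the strong shock in \S6 and the stability of the weak shock in \S7. In \S8 we comment on what remains open. The two appendices treat the nonlocal oblique derivative problem and the shock polar.

\section{Mathematical Setup and the Main Theorems}

Fix a uniform supersonic state $U_0^-$, a wedge angle below the critical angle, and a corresponding subsonic state $U_0^+$ on the shock polar. The two faces of the wedge do not interact while the shocks are attached, so we consider only the upper one. We rotate the coordinates so that this face is $\Wl=\{x_1>0,\ x_2=0\}$, and choose units such that
\[
\rho_0^+=c_0^+=1,\qquad \uu_0^+=(M,0),\qquad 0<M<1 .
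\]
The background shock and the subsonic region are
\[
\Sh=\{r\ttau:r>0\},\qquad Q=\{0<\arg\xx<\beta\},\qquad 0<\beta<\tfrac\pi2,
\]
where $\ttau=(\cos\beta,\sin\beta)$. The normal $\nnu=(\sin\beta,-\cos\beta)$ points into $Q$. Set
\[
M_\nu=M\sin\beta,\quad M_\tau=M\cos\beta,\quad d_0=\sqrt{1-M^2},\quad d=\sqrt{1-M_\nu^2},\quad
k=\Big(\frac{c_0^-}{\uu_0^-\cdot\nnu}\Big)^2<1 .
\]
Note that $d^2=d_0^2+M_\tau^2$. Define $\omega\in(0,\frac\pi2)$ and the \emph{corner exponent} $\mu$ by
\begin{equation}\label{mu}
(\cos\beta,d_0\sin\beta)=d(\cos\omega,\sin\omega),\qquad
\mu=\frac1\omega\arctan\frac{kM_\tau^2-d_0^2}{2d_0M_\nu M_\tau}.
\end{equation}
Then $\mu>0$ on $\TS$ and $\mu<0$ on $\THa$; see Appendix B.

Let $T>0$. An \emph{incoming flow} is a smooth function $U^-(t,\xx)$ on $\R^3$ that solves \eqref{Euler} for $0\le t\le T$ and equals $U_0^-$ on $\{t\le0,\ \xx\cdot\nnu\ge0\}$. Thus the disturbance does not reach the shock before time zero.

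\begin{definition}\label{def-att}
An \emph{attached solution} up to time $T$ consists of a Lipschitz function $\psi(t,x_2)$ with $\psi(t,0)=0$ and a bounded function $U$, with $\inf p>0$, on
\[
\Omega=\{t<T,\ x_2>0,\ x_1>x_2\cot\beta+\psi(t,x_2)\},
\]
such that $(U,\psi)=(U_0^+,0)$ for $t\le0$ and
\begin{equation}\label{weak}
\int_\Omega\FF(U):\nabla_{t,\xx}\Phi=\int_\Gamma\Phi\cdot\FF(U^-)\mathbf N
\end{equation}
for all $\Phi\in C_c^\infty(\{t<T\};\R^4)$ whose $x_2$-momentum component vanishes on $\{x_2=0\}$. Here $\Gamma$ is the front $\{x_1=x_2\cot\beta+\psi\}$, and $\mathbf N$ is its unit normal pointing out of $\Omega$. The \emph{deviation} of the solution is
\[
\cD_T=\|U-U_0^+\|_{L^\infty(\Omega)}+\|\nabla_{t,x_2}\psi\|_{L^\infty}.
\]
\end{definition}

Identity \eqref{weak} contains system \eqref{Euler}, the slip condition, and the Rankine--Hugoniot conditions.

We next introduce the function spaces. Fix $q>2$ and set $\alpha=1-\frac2q$. When $\mu>0$, we take $q$ so close to $2$ that $\alpha<\mu$. When $\mu<0$, any $q>2$ is allowed. Let $\{\zeta_i\}$ be a smooth partition of unity formed by the integer translates of one compactly supported function. \emph{Throughout the paper, the spaces $L^q$, $W^{1,q}$, $C^\alpha$, and $B:=W^{1-1/q,q}(\Sh)$ carry the norm $(\sum_i\|\zeta_if\|^2)^{1/2}$ built from their usual norm.} With this convention, $L^q\subset L^2$, $W^{1,q}\subset H^1\cap C^\alpha$, and $B\subset L^2\cap C^\alpha$. For functions of $\yy=(y_1,y_2)\in\overline Q$, write $\po_j=\po_{y_j}$ and define, with the natural norms,
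\begin{align*}
E&=\{f\in C^\alpha(\overline Q):\ \po_1f\in L^q,\ f|_\Sh\in B\},\\
\mathcal Z&=\{z:\ z,\nabla z\in E,\ z|_{\Wl}=0\},\\
X&=\{(Z_1,Z_2,p,a,S)\in\mathcal Z^2\times W^{1,q}\times E^2:\ Z_2|_\Sh=0\}.
\end{align*}
The space $E$ is an algebra containing $W^{1,q}$. The integer $j_0$ below is fixed in \S6 and depends only on the background states and $q$.

\begin{definition}\label{def-reg}
An attached solution is \emph{regular} if there is
\[
W=(Z,\,p-p_0^+,\,a-M,\,S-S_0^+)\in C^{j_0}((-\infty,T];X),\qquad W=0\ \text{ for }t\le0,
\]
such that $(\po_t+M\po_1)Z_1=0$, the map $\yy\mapsto\xx=\yy+Z(t,\yy)$ is a diffeomorphism of $Q$ onto the section of $\Omega$ at time $t$, and
\begin{equation}\label{u}
U(t,\xx(t,\yy))=(p,\uu,S)(t,\yy),\qquad \uu=\po_t\xx+a\,\po_1\xx .
\end{equation}
\end{definition}

Here $y_2$ is the height at which a particle has crossed the shock, and $Z_1$ is the displacement $\psi$ of the front, transported with speed $M$. A solution that is smooth up to the boundary of $\Omega$ and is undisturbed outside a bounded set is regular for a short time. However, a regular solution need only be H\"older continuous in space.

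For $\sigma>1$ and $L>0$, we use the Gevrey norm
$\|h\|_{\sigma,L}=\sup_j L^{-|j|}(|j|!)^{-\sigma}\|\po^jh\|_{L^\infty}$.

\begin{theorem}[Stability of the weak shock]\label{thm-weak}
Let $U_0^+$ be any state on arc $\TS$. There is $\sigma_0>1$ with the following property. For all $\sigma\in(1,\sigma_0)$ and $L,T>0$, there are $\ve_0,C>0$ such that, if $U^-$ is an incoming flow and $h=U^--U_0^-$ is supported in $\{|t|+|\xx|\le L\}$, then the following hold:
\begin{enumerate}
\item[\rm(i)] If $\|h\|_{\sigma,L}\le\ve_0$, there is a regular attached solution up to time $T$. It is subsonic and satisfies the entropy condition, $W$ is smooth in $t$, and
\[
\cD_T+\|W\|_{C^{j_0}((-\infty,T];X)}\le C\|h\|_{\sigma,L}.
\]
\item[\rm(ii)] Every regular attached solution with $\|W\|_{C^{j_0}((-\infty,T];X)}+\|h\|_{C^{j_0}}\le\ve_0$ satisfies $\cD_T\le C\|h\|_{C^{j_0}}$.
\end{enumerate}
\end{theorem}

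\begin{theorem}[Instability of the strong shock]\label{thm-strong}
Let $U_0^+$ be any state on arc $\THa$. There is $h_*\in C_c^\infty(\R^2)$, supported in $\{\xx\cdot\nnu\le0\}$ and belonging to every Gevrey class of order $\sigma>1$, such that the incoming flows
\begin{equation}\label{spot}
U^-_\delta=\big(p_0^-,\ \uu_0^-,\ S_0^-+\delta h_*(\xx-t\uu_0^-)\big),\qquad \delta\in\R,
\end{equation}
have the following properties:
\begin{enumerate}
\item[\rm(i)] For every $\delta\ne0$ and every $T>0$, there is no regular attached solution up to time $T$.
\item[\rm(ii)] For all $T,K>0$, there is $\delta_0>0$ such that, if $0<|\delta|<\delta_0$, every attached solution up to time $T$, regular or not, satisfies $\cD_T>K|\delta|$.
\end{enumerate}
\end{theorem}

\begin{remark}
The flows \eqref{spot} solve \eqref{Euler} exactly, and Theorem \ref{thm-weak} applies to such flows after a cutoff in time. More generally, any small, compactly supported Gevrey perturbation of the initial data in $\{\xx\cdot\nnu\le0\}$ generates an incoming flow. Indeed, the Cauchy problem in the plane has a Gevrey solution, and the disturbance stays in that half-plane for $t\le0$ because $\uu_0^-\cdot\nnu>c_0^-$. Thus acoustic, vortical, and entropy disturbances are all covered.
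\end{remark}

\section{Reformulation of the Problem and Reduction to an Acoustic System}

\subsection{The equations in the fixed sector}
Let $J=\det\nabla_\yy\xx$. By \eqref{u}, the material derivative is $D=\po_t+a\po_1$. Near the background, the Rankine--Hugoniot conditions give the downstream state as an analytic function $\cH$ of the upstream state and the speed and slope of the front. Consider the system
\begin{align}
&\po_tZ_1+M\po_1Z_1=0,\label{E1}\\
&\po_1(\rho Ja)+\po_t(\rho J)=0,\label{E2}\\
&\po_1S+a^{-1}\po_tS=0,\label{E3}\\
&\po_1\Big(\frac{|\uu|^2}2-\uu\cdot\po_t\xx+\frac{\gamma p}{(\gamma-1)\rho}\Big)
+\po_t(\uu\cdot\po_1\xx)+\theta a^{-1}\po_tS=0,\label{E4}\\
&\rho JDu_2+\po_1x_1\,\po_2p-\po_2x_1\,\po_1p=0\label{E5}
\end{align}
in $Q$, with the boundary condition
\begin{equation}\label{E6}
U-\cH\big(U^-(t,y_1+Z_1,y_2),\,\po_tZ_1,\,\ttau\cdot\nabla Z_1\big)=0\qquad\text{on }\Sh .
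\end{equation}
We write \eqref{E1}--\eqref{E6} as $\cN(W;U^-)=0$.

\begin{lemma}\label{lem-equiv}
Let $W\in C^{j_0}((-\infty,T];X)$ be small and vanish for $t\le0$, and let $U^-$ be close to $U_0^-$ on the front. Then $W$ defines a regular attached solution if and only if $\cN(W;U^-)=0$.
\end{lemma}

\begin{proof}
Under the $C^1$ map $\yy\mapsto\xx$, a conservation law $\po_t(\rho f)+\nabla\cdot(\rho f\uu+\mathbf q)=0$ becomes
\[
\po_t(\rho Jf)+\po_1(\rho Jaf)+\nabla_\yy\cdot\big(J(\nabla_\yy\xx)^{-1}\mathbf q\big)=0 .
\]
The mass equation is therefore \eqref{E2}. Since $p\in W^{1,q}$ and the columns of $J(\nabla_\yy\xx)^{-1}$ are divergence-free, the momentum equation becomes $\rho D\uu+\nabla_\xx p=0$ almost everywhere. Since $\nabla_\yy\cdot(J(\nabla_\yy\xx)^{-1}\uu)=\po_tJ+\po_1(Ja)$, the energy equation then reduces to $\theta DS=0$. The left side of \eqref{E4} equals
\[
\po_1\xx\cdot(D\uu+\rho^{-1}\nabla_\xx p)+\theta a^{-1}DS,
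\]
and that of \eqref{E5} equals $J(\rho Du_2+\po_{x_2}p)$. Finally, $U$ is continuous up to the boundary, so the boundary conditions in \eqref{weak} hold pointwise. The slip condition and the attachment follow from $Z|_{\Wl}=0$.
\end{proof}

Collect the coefficients in the vector
\[
V=\big(\po_tZ,\ \nabla Z,\ p,\ a,\ S,\ U^-(t,y_1+Z_1,y_2)\big),
\]
and let $V_0$ be its background value. The left sides of \eqref{E2}--\eqref{E4}, of \eqref{E5}, and of \eqref{E6} have the respective forms
\begin{equation}\label{structure}
\po_1H_1(V)+K_1(V)\po_tV,\qquad K_2(V)\cdot(\po_tV,\po_1V,\po_2p),\qquad H_2(V),
\end{equation}
with analytic $H_i$ and $K_i$, where only $H_2$ depends on the last component of $V$. Let $E'=E+\po_1E\subset L^q$ and $\mathcal Z'=\mathcal Z+\po_1\mathcal Z$, with the usual norm of a sum. Then $\cN$ is a smooth function of small $(W,\po_tW,\po_t^2W)\in X^3$ with values in
\[
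Y=\mathcal Z'\times(E')^3\times L^q\times B^4 .
\]

For a \emph{constant} vector $V$, we linearize \eqref{E1} and \eqref{structure} at $V$, keeping the last component of $V$ fixed, and replace $\po_t$ by $s\in\C$. This gives the \emph{frozen operator} $\cL_V(s):X\to Y$. It is a quadratic polynomial in $s$ and is holomorphic in $V$ near $V_0$. From now on, $\Re s>0$, and
\[
A\lesssim A'\qquad\text{means}\qquad A\le C\big(|s|+1/\Re s\big)^NA',
\]
where $C$ and $N$ depend only on the background states and $q$, and may change from line to line.

\subsection{The acoustic problem}
Let $P=(p,u,v)$, and define the symmetric matrices $A(\xxi)=\xi_1A_1+\xi_2A_2$ by
\[
A(\xxi)P=M\xi_1P+(\xi_1u+\xi_2v,\ \xi_1p,\ \xi_2p).
\]
Given $\bb_0,\bb_1\in\R^3$, consider the problem
\begin{equation}\label{ac}
sP+A_1\po_1P+A_2\po_2P=f\ \text{ in }Q,\qquad P-s\phi\,\bb_0-\phi'\bb_1=g\ \text{ on }\Sh,
\end{equation}
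where $f=(f_0,f_1,f_2)$ and $\phi=\phi(r)$. We write it as $\cA(s)(P,\phi)=(f,g)$, with
\begin{align*}
&\cA(s):\cX\to\cY:=(L^q)^3\times B^3,\qquad B^1:=\{\phi:\ \phi,\phi'\in B,\ \phi(0)=0\},\\
&\cX:=\{(P,\phi):\ p,v\in W^{1,q},\ v|_{\Wl}=0,\ u,\po_1u\in L^q,\ u|_\Sh\in B,\ \phi\in B^1\}.
\end{align*}
At the background, $\phi$ is $\frac2{\gamma+1}$ times the normal displacement of the front, and by Appendix B,
\begin{equation}\label{b}
\bb_0=\big(-2M_\nu,\ (1+k)\nnu\big),\qquad \bb_1=M_\tau\bb_0+\big(0,\ d^2M_\nu^{-1}\ttau\big).
\end{equation}
The $p$-component and the $v$-component of $\bb_1$ are
\begin{equation}\label{b13}
-2M_\nu M_\tau\ne0\qquad\text{and}\qquad (d_0^2-kM_\tau^2)/M\ne0 .
\end{equation}
In \eqref{ac}, we allow all real parameters $(M,\beta,\bb_0,\bb_1)$ in a small neighborhood of their background values. The estimates will be uniform in this neighborhood.

\begin{lemma}\label{lem-tr}
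For a constant $a$ near $M$, the map $z\mapsto((s+a\po_1)z,\,z|_\Sh)$ is an isomorphism from $E$ onto $E'\times B$ and from $\mathcal Z$ onto $\mathcal Z'\times B^1$. The norms of the inverses are $\lesssim1$.
\end{lemma}

\begin{proof}
If the right side is $f+\po_1\tilde f$, we subtract $\tilde f/a$ from $z$. Thus we may assume that the right side $f$ belongs to $E$, respectively $\mathcal Z$. After the shear $y_1\mapsto y_1-y_2\cot\beta$, the sector is a quadrant and
\begin{equation}\label{trform}
z(\yy)=e^{-sy_1/a}z(0,y_2)+\frac1a\int_0^{y_1}e^{-sy'/a}f(y_1-y',y_2)\,dy' .
\end{equation}
This bounds $z$ in $C^\alpha$, and the equation bounds $\po_1z$. In the second case, we apply the first case also to $\po_2z$, use $\po_1z=(f-sz)/a$, and note that $z=0$ for $y_2=0$.
\end{proof}

\begin{lemma}\label{lem-red}
Let $V$ be real and close to $V_0$, and let $c$ be the corresponding sonic speed. There are parameters in \eqref{ac}, depending continuously on $V$, and a bounded operator $\Pi_V:Y\to\cY$ such that the solutions $\dot W\in X$ of $\cL_V(s)\dot W=\ff$ correspond one-to-one to the solutions $(P,\phi)\in\cX$ of $\cA(s/c)(P,\phi)=\Pi_V\ff$. Moreover,
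\[
\|\dot W\|_X\lesssim\|(P,\phi)\|_\cX+\|\ff\|_Y .
\]
On pure boundary data, $\Pi_{V_0}$ simply drops the entropy component.
\end{lemma}

\begin{proof}
Now $D=s+a\po_1$ and $\dot\uu=D\dot Z+\dot a\,\po_1\xx$. The interior equations are
\begin{gather}
(s+M\po_1)\dot Z_1=\ff_1,\qquad D\dot S=a\ff_3,\label{L1}\\
D\big(\dot\rho/\rho+\nabla_\xx\cdot\dot Z\big)+\po_1\dot a=\ff_2/(\rho J),\label{L2}\\
D(\dot\uu\cdot\po_1\xx)+\po_1\dot p/\rho=\ff_4-\theta\ff_3,\qquad
D\dot u_2+\po_{x_2}\dot p/\rho=\ff_5/(\rho J).\label{L3}
\end{gather}
The left side of \eqref{L2} equals $D\dot\rho/\rho+\nabla_\xx\cdot\dot\uu$, and $\dot\rho/\rho=\dot p/(\gamma p)-\dot S/(\gamma c_v)$. Map $Q$ by the constant matrix $\nabla_\yy\xx$, and take Euclidean axes along $\po_1\xx$ and its unit normal $\mathbf n$. Then $P=(\dot p/(\rho c),\dot\uu)$ and a constant multiple $\phi$ of $\dot Z_1|_\Sh$ solve a problem of the form \eqref{ac} with frequency $s/c$. This defines $\Pi_V$. The pair belongs to $\cX$, because $v=D(\dot Z\cdot\mathbf n)$ is in $W^{1,q}$ and vanishes on $\Wl$.

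Conversely, let $(P,\phi)$ be given. The boundary condition gives the traces of $\dot S$ and $\dot\uu$ in $B$. By Lemma \ref{lem-tr}, \eqref{L1} determines $\dot Z_1\in\mathcal Z$ and $\dot S\in E$, and the first equation in \eqref{L3} shows that $\dot\uu\cdot\po_1\xx\in E$. Next, $z=\dot Z\cdot\mathbf n$ is determined by $Dz=v$ and $z|_\Sh=n_1\dot Z_1|_\Sh$. By \eqref{trform}, $z$ and $\po_1z$ are in $W^{1,q}$, and $z=0$ on $\Wl$. Hence $\dot Z,\po_1\dot Z\in W^{1,q}$, and the relation $\dot\uu=D\dot Z+\dot a\,\po_1\xx$ determines $\dot a\in E$. The trace of $\nabla\dot Z$ on $\Sh$ is a combination of $\po_1\dot Z|_\Sh$ and $\phi'$, so it lies in $B$. Applying Lemma \ref{lem-tr} to \eqref{L2}, we find $\nabla_\xx\cdot\dot Z\in E$, and therefore $\po_2\dot Z_2\in E$. Each step costs a factor $\lesssim1$.
\end{proof}

\section{A Functional Equation for the Shock-Front}

In this section we estimate the front $\phi$ in \eqref{ac} when $f=0$, and we find the constraint on the data for the strong shock.

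\subsection{Plane waves}
For $z\in\C$, set
\[
\xxi(z)=\Big(\frac{M+\cos z}{d_0^2},\ \frac{\sin z}{d_0}\Big),\qquad \lv(z)=\big(1+M\xi_1(z),\,-\xxi(z)\big).
\]
Since $(1+M\xi_1)^2=\xi_1^2+\xi_2^2$, we have $(I+A(\xxi))\lv=0$. Thus the interior equation in \eqref{ac} implies
\begin{equation}\label{div}
\nabla\cdot\Big(e^{-s\xxi(z)\cdot\xx}\big(\lv(z)\cdot A_1P,\ \lv(z)\cdot A_2P\big)\Big)=e^{-s\xxi(z)\cdot\xx}\,\lv(z)\cdot f,
\end{equation}
where all products are bilinear. With $\ee_\vt=(\cos\vt,d_0^{-1}\sin\vt)$, we have $\ttau=d\,\ee_\omega$ and
\begin{equation}\label{phase}
\xxi(z)\cdot\ee_\vt=d_0^{-2}\big(M\cos\vt+\cos(z-\vt)\big).
\end{equation}
Define
\[
\lambda(\zeta)=\xxi(\omega-\zeta)\cdot\ttau=\frac{M_\tau+d\cos\zeta}{d_0^2},\qquad
\Delta(\zeta)=\lv(\omega-\zeta)\cdot A(\nnu)\big(\bb_0+\lambda(\zeta)\bb_1\big).
\]
The function $\Delta$ is a real trigonometric polynomial of degree two. We show in Appendix B that, at the background, $\Delta(0)>0$ and
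\begin{gather}
C^{-1}e^{2|\Im\zeta|}\le|\Delta(\zeta)|\le Ce^{2|\Im\zeta|}\qquad\text{for }0\le\Re\zeta\le\pi,\label{Lop}\\
\lim_{y\to\pm\infty}\arg\Delta(iy)=\pm\eta\omega,\qquad \eta=\frac\pi{2\omega}-\mu>0,\label{index}
\end{gather}
where the argument is continuous and vanishes at $y=0$. For nearby parameters, \eqref{Lop} persists, and so does the limit in \eqref{index} with a nearby value of $\eta$.

\subsection{A Riemann--Hilbert problem in a strip}
Let $\Psi$ be the holomorphic function without zeros in the strip $|\Re z|\le\omega$ such that $\Psi(0)=1$ and $\arg\Psi$ is the bounded harmonic function with the values $\arg\Delta(iy)$ at the points $\pm(\omega-iy)$. By symmetry, $\Psi$ is even and $\Psi(\bar z)=\overline{\Psi(z)}$. Hence
\begin{equation}\label{Psi}
\Psi(\omega-iy)/\Delta(iy)\quad\text{is positive and even in }y .
\end{equation}
The convergence in \eqref{index} is exponential, together with the derivatives. Thus $\Psi'/\Psi$ is bounded and tends exponentially to $\mp i\eta$ as $\Im z\to\pm\infty$. In particular, $|\Psi(z)|$ is comparable to $e^{\eta|\Im z|}$.

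\begin{lemma}\label{lem-RH}
Let $F$ be odd, bounded, and holomorphic on $|\Re z|\le\omega$. Let $G_0\in L^\infty(\R)$ be such that $(F(\omega-iy)-G_0(y))/\Delta(iy)$ is even in $y$. Then
\begin{equation}\label{RHest}
|F(z)|\le Ce^{|\Im z|}\|G_0\|_{W^{1,\infty}}\qquad\text{for }|\Re z|\le\omega .
\end{equation}
If $\eta>\frac\pi{2\omega}$, then also
\begin{equation}\label{RHcon}
\int_\R G_0(y)\,\frac{\sinh(\pi y/2\omega)}{\Psi(\omega-iy)}\,dy=0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\Theta=F/\Psi$ is odd and is $O(e^{-\eta|\Im z|})$. By \eqref{Psi},
\[
\Theta(\omega+iy)+\Theta(-\omega+iy)=\jmath(y):=\frac{G_0(-y)}{\Psi(\omega+iy)}-\frac{G_0(y)}{\Psi(\omega-iy)} .
\]
Denote the Fourier transform in $y$ by a tilde. For $|\Im\xi|<\eta$, Cauchy's theorem shows that the transform of $\Theta(x+iy)$ is $e^{\xi x}\tilde\Theta(\xi)$, where $\tilde\Theta$ is the transform of $\Theta(iy)$. Therefore
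\[
2\cosh(\omega\xi)\,\tilde\Theta(\xi)=\tilde\jmath(\xi)\qquad\text{for }|\Im\xi|<\eta .
\]
If $\eta>\frac\pi{2\omega}$, we take $\xi=\frac{i\pi}{2\omega}$ and obtain \eqref{RHcon}.

In general, choose $\eta'\in(\max\{0,\eta-1\},\eta)$ with $\cos(\eta'\omega)\ne0$. The multiplier $e^{\xi x}/\cosh(\omega\xi)$ is bounded on the lines $\Im\xi=\pm\eta'$, uniformly for $|x|\le\omega$. By Plancherel's theorem,
\[
\|e^{\pm\eta'y}\Theta(x+iy)\|_{H^1(\R)}\le C\|e^{\pm\eta'y}\jmath\|_{H^1(\R)}\le C\|G_0\|_{W^{1,\infty}} .
\]
Since $H^1(\R)\subset L^\infty$ and $\eta-\eta'<1$, this gives \eqref{RHest}.
\end{proof}

When $\mu<0$, we define, at the background parameters,
\[
\varpi(y)=\frac{\sinh(\pi y/2\omega)}{\Psi(\omega-iy)}\,A(\nnu)\lv(\omega-iy),\qquad\text{so that}\quad
|\varpi(y)|\le Ce^{(1+\mu)|y|}.
\]

\subsection{Estimate of the front}
We write $\hat g(\xi)=\int_0^\infty e^{-\xi r}g(r)\,dr$.

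\begin{proposition}\label{prop-front}
If $(P,\phi)\in\cX$ and $\cA(s)(P,\phi)=(0,g)$, then $\|\phi\|_{L^2}\lesssim\|g\|_B$. At a background with $\mu<0$, we also have
\begin{equation}\label{con}
\int_\R\varpi(y)\cdot\hat g\big(s\lambda(iy)\big)\,dy=0 .
\end{equation}
\end{proposition}

\begin{proof} There are three steps.

{\bf 1.} \emph{The functional equation.} The second equation in \eqref{ac} can be written as
\begin{equation}\label{ueq}
(s+M\po_1)(u+p/M)=f_1+sp/M .
\end{equation}
Since $f=0$, it follows that $P$ is bounded. Extend $P$ across $\Wl$, with $p,u$ even and $v$ odd in $x_2$. For $|\vt|\le\omega$, consider the flux through a ray:
\[
F(z)=\int_{\R_+\ee_\vt}e^{-s\xxi(z)\cdot\xx}\,\lv(z)\cdot(A_1P\,dx_2-A_2P\,dx_1).
\]
It is holomorphic on the set where $\Re(s\xxi(z)\cdot\ee_\vt)>0$. If this inequality holds for two rays, the exponential decays in the sector between them, and the two fluxes agree by \eqref{div}. Thus $F$ is a single holomorphic function on the union of these sets. It is odd by the reflection symmetry. Taking $\vt=\Re z$ and using \eqref{phase}, we see that $F$ is defined and bounded on $|\Re z|\le\omega$. Taking $\vt=\omega$ and using $\phi(0)=0$, we find that, whenever $\Re(s\lambda(\zeta))>0$,
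\begin{equation}\label{FE}
F(\omega-\zeta)=s\Delta(\zeta)\,\hat\phi(s\lambda(\zeta))+G(\zeta),\qquad
G(\zeta):=\lv(\omega-\zeta)\cdot A(\nnu)\,\hat g(s\lambda(\zeta)).
\end{equation}
Since $\lambda$ is even, Lemma \ref{lem-RH} applies with $G_0(y)=G(iy)$. As $\lambda(iy)$ is real and comparable to $e^{|y|}$, we have $\|G_0\|_{W^{1,\infty}}\lesssim\|g\|_{L^\infty}$. This proves \eqref{con}, and it shows that
\begin{equation}\label{Fest}
|F(z)|\lesssim e^{|\Im z|}\|g\|_{L^\infty}
\end{equation}
for $|\Re z|\le\omega$.

{\bf 2.} \emph{Finitely many reflections.} Fix $y\in\R$, and let
\[
\Upsilon(x)=d_0^2\Re\big(s\lambda(x+iy)\big)=M_\tau\Re s+R\cos(x-x_0),
\]
where $R\ge d\Re s>M_\tau\Re s$. We have $\Upsilon(0)\ge d\Re s$ and $\Upsilon(\pi)<0$. Hence $\Upsilon$ has exactly one zero $x_*$ in $(0,\pi)$, and we may take $x_*-x_0\in(\frac\pi2,\pi)$. If $x_*\ge2\omega$, the minimum of $\Upsilon$ on $[0,x_*-2\omega]$ is attained at an endpoint, and
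\[
\Upsilon(x_*-2\omega)=2R\sin\omega\,\sin(x_*-x_0-\omega)\ge2R\sin\omega\,\min\{\sin\omega,\cos\omega\}.
\]
Therefore $|G(\pm\zeta)|\lesssim e^{|y|}\|g\|_{L^\infty}$ for $\zeta=x+iy$ with $0\le x\le x_*-2\omega$. For these $\zeta$, equation \eqref{FE} at $\pm\zeta$ and the oddness of $F$ give
\[
F(\zeta+\omega)=G(-\zeta)-\frac{\Delta(-\zeta)}{\Delta(\zeta)}\big(F(\zeta-\omega)+G(\zeta)\big).
\]
The quotient is bounded by \eqref{Lop}. After at most $\frac\pi{2\omega}$ applications of this identity, we obtain \eqref{Fest} at $z=\pm(\zeta-\omega)$ for all $\zeta=x+iy$ with $0\le x<x_*$.

{\bf 3.} \emph{Conclusion.} Every $\xi$ with $\Re\xi>0$ equals $s\lambda(\zeta)$ for such a point $\zeta$, and then $1+|\xi/s|\le Ce^{|y|}$. From \eqref{FE}, \eqref{Fest}, and \eqref{Lop},
\[
|\hat\phi(\xi)|\lesssim\frac{\|g\|_{L^\infty}+|\hat g(\xi)|}{|s|+|\xi|}\qquad\text{for }\Re\xi>0 .
\]
Plancherel's theorem yields $\|\phi\|_{L^2}\lesssim\|g\|_{L^\infty}+\|g\|_{L^2}$.
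\end{proof}

The next lemma shows that the constraint \eqref{con} is nontrivial in every direction.

\begin{lemma}\label{lem-nontr}
Let $\mu<0$ and $\gv\in\R^3\setminus\{0\}$. Then $(\varpi(y)+\varpi(-y))\cdot\gv$ is not identically zero.
\end{lemma}

\begin{proof}
Otherwise, by \eqref{Psi}, the $2\pi$-periodic meromorphic function $\lv(\omega-\zeta)\cdot A(\nnu)\gv/\Delta(\zeta)$ is even. By \eqref{Lop}, it has no poles in $0\le\Re\zeta\le\pi$ and tends to zero there as $|\Im\zeta|\to\infty$. Hence it is entire and vanishes identically. The vectors $\lv(z)$ span $\C^3$, and $A(\nnu)$ has the nonzero eigenvalues $M_\nu$ and $M_\nu\pm1$. Thus $\gv=0$, which is a contradiction.
\end{proof}

\section{Estimates and Solvability of the Linearized Problem}

\subsection{The a priori estimate}
We use the following case of the $L^q$ theory of corner problems \cite{Kon,MP}. Consider a sector of opening $\omega$, and assume that $\mu\omega\notin\pi\mathbb Z$ and $\alpha\ne\mu+j\pi/\omega$ for all $j\in\mathbb Z$. If $w\in W^{1,q}$ is real on the first side, then
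\begin{equation}\label{corner}
\|w\|_{W^{1,q}}\le C\big(\|\bar\po w\|_{L^q}+\|\Im(e^{-i\mu\omega}w)\|_{B}+\|w\|_{L^q}\big),
\end{equation}
where the norm of $B$ is taken on the second side. The numbers $\mu+j\pi/\omega$ are the degrees of the homogeneous solutions. The value $w(0)$ is determined by the boundary data, and after it is subtracted, Hardy's inequality reduces \eqref{corner} to the weighted estimate in \cite{MP}. The assumptions hold for our choice of $q$, because $\mu\ne0$, $|\mu|\omega<\frac\pi2$, and $\mu+\frac\pi\omega>1$.

\begin{proposition}\label{prop-apriori}
For all $(P,\phi)\in\cX$, we have $\|(P,\phi)\|_\cX\lesssim\|\cA(s)(P,\phi)\|_\cY$.
\end{proposition}

\begin{proof}
Let $(f,g)=\cA(s)(P,\phi)$.

{\bf 1.} Eliminating $\po_1u$ from \eqref{ac}, we obtain
\begin{equation}\label{CR}
M\po_2v-d_0^2\po_1p=Mf_0-f_1-s(Mp-u),\qquad M\po_1v+\po_2p=f_2-sv .
\end{equation}
For the real and imaginary parts of $(p,v)$ separately, this is the Cauchy--Riemann system for $w=d_0p+iMv$ in the variable $x_1+id_0x_2$, which ranges over a sector of opening $\omega$. By \eqref{mu} and \eqref{b13}, the elimination of $\phi'$ from the boundary condition expresses $\Im(e^{-i\mu\omega}w)$ through $g$ and $s\phi$. Estimate \eqref{corner} is stable under small changes of the parameters, so that
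\[
\|(p,v)\|_{W^{1,q}}\lesssim\|(f,g)\|_\cY+\|P\|_{L^q}+\|\phi\|_B .
\]
The boundary condition then bounds $\phi'$ and $u|_\Sh$ in $B$. Equation \eqref{ueq} bounds $\|u\|_{L^q}$ in terms of $f_1$, $p$, and $P|_\Sh$ in $L^q$, and it also bounds $\po_1u$. Hence
\[
\|(P,\phi)\|_\cX\lesssim\|(f,g)\|_\cY+\|(p,v)\|_{L^q}+\|\phi\|_{W^{1,q}} .
\]
The energy identity for the symmetric system \eqref{ac} has no contribution from $\Wl$. It gives $\|P\|_{L^2}\lesssim\|f\|_{L^2}+\|P|_\Sh\|_{L^2}$. For $0<\epsilon<1$, we also have the interpolation inequalities
\[
\|w\|_{L^q}\le\epsilon\|w\|_{W^{1,q}}+C\epsilon^{-N}\|w\|_{L^2},\qquad
\|\phi\|_{W^{1,q}}\le\epsilon\|\phi\|_{B^1}+C\epsilon^{-N}\|\phi\|_{L^2}.
\]
Combining these estimates, we conclude that
\begin{equation}\label{low}
\|(P,\phi)\|_\cX\lesssim\|(f,g)\|_\cY+\|\phi\|_{L^2}.
\end{equation}

{\bf 2.} Extend $f$ by zero to the upper half-plane, and then to $\R^2$ with $f_0,f_1$ even and $f_2$ odd in $x_2$. Let $P^f=(p^f,u^f,v^f)$ be the $L^2$ solution of the interior equations in $\R^2$, obtained by the Fourier transform. Then $\|P^f\|_{L^2}\le\|f\|_{L^2}/\Re s$, and $v^f$ is odd. By \eqref{CR}, $(p^f,v^f)$ is bounded in $H^1\subset L^q$. By \eqref{ueq}, $u^f$ is bounded in $L^q$. By \eqref{CR} again, $(p^f,v^f)$ is bounded in $W^{1,q}$. Since $f_1=0$ to the left of $\Sh$,
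\[
Mu^f=-p^f+s(s+M\po_1)^{-1}p^f\qquad\text{on }\Sh .
\]
Thus $\|(P^f,0)\|_\cX\lesssim\|f\|_{L^q}$. Proposition \ref{prop-front}, applied to $(P-P^f,\phi)$, gives $\|\phi\|_{L^2}\lesssim\|g-P^f|_\Sh\|_B$. Together with \eqref{low}, this proves the estimate.
\end{proof}

At a background with $\mu<0$, the last step also shows that the functional
\begin{equation}\label{O}
\cO(s)(f,g)=\int_\R\varpi(y)\cdot\big(g-P^f|_\Sh\big)^{\wedge}\big(s\lambda(iy)\big)\,dy
\end{equation}
vanishes on the range of $\cA(s)$. It is holomorphic in $s$, and its norm is $\lesssim1$, because the integrand is $O(e^{\mu|y|})$.

\subsection{Solvability at a real frequency}

\begin{proposition}\label{prop-onto}
At the background parameters, $\cA(1)$ is onto if $\mu>0$, and its range has codimension at most one if $\mu<0$.
\end{proposition}

\begin{proof}
The range is closed by Proposition \ref{prop-apriori}. Every $g\in B^3$ is the boundary datum of an element of $\cX$. Indeed, by \eqref{b13}, we can choose $\phi'(0)$ so that the $v$-component of $g+\phi\bb_0+\phi'\bb_1$ vanishes at the origin, and then extend this trace to $Q$ with $v=0$ on $\Wl$. By density, it remains to consider $g=0$ and real $f\in C_c^\infty(Q)$.

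Write $D=1+M\po_1$ and $\sT=1+M_\tau\po_r$, so that $D=\sT+M_\nu\po_\nnu$ on $\Sh$. Let
\[
\cK p(r)=\frac1{M_\tau}\int_0^re^{-(r-r')/M_\tau}p(r'\ttau)\,dr',
\]
which is the inverse of $\sT$ with zero initial value. Introduce polar coordinates by $x_1+id_0x_2=\varrho e^{i\vt}$, and consider the scalar problem
\begin{equation}\label{scalar}
\left\{\begin{aligned}
&(\po_1^2+\po_2^2-D^2)p=\po_1f_1+\po_2f_2-Df_0&&\text{in }Q,\\
&\po_2p=0&&\text{on }\Wl,\\
&\mathcal Bp:=-\varrho^{-1}p_\vt-\tan(\mu\omega)\,p_\varrho-c_1p-c_2(p-\cK p)=0&&\text{on }\Sh,
\end{aligned}\right.
\end{equation}
where
\[
c_1=\frac{2M_\nu^2+1+k}{2M_\nu dd_0}>0,\qquad c_2=\frac{d}{2M_\nu M_\tau^2d_0}>0 .
\]
By Lemma \ref{lem-A}, there is a solution $p\in W^{1,q}$, and $p(\mathbf 0)=0$ if $\mu>0$.

We claim that $(f,0)$ is in the range whenever $p(\mathbf 0)=0$. Set $\phi=-\cK p/(2M_\nu)$. Then $\phi\in B^1$, $\phi'(0)=0$, and the $p$-component of the boundary condition in \eqref{ac} holds. Define $(u,v)$ on $\Sh$ by the other two components, and in $Q$ by $D(u,v)=(f_1,f_2)-\nabla p$. The defect
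\[
\mathfrak e=Dp+\po_1u+\po_2v-f_0
\]
satisfies $D\mathfrak e=0$ by the first equation in \eqref{scalar}. On $\Sh$, the normal and tangential components of $(u,v)$ are $u_\nu=-(1+k)p/(2M_\nu)$ and $u_\tau=d^2\phi'/M_\nu$, and $M_\nu\po_\nnu u_\nu=-\po_\nnu p-\sT u_\nu$. Therefore
\[
M_\nu\mathfrak e=-d^2\po_\nnu p+M_\nu\sT p-\sT u_\nu+d^2\phi''=-dd_0\,\mathcal Bp=0\qquad\text{on }\Sh .
\]
In the second equality we have used \eqref{mu} and the identities
\[
(\cK p)''=\frac{p_r}{M_\tau}-\frac{p-\cK p}{M_\tau^2},\qquad
d^2\po_\nnu-M_\nu M_\tau\po_r=-dd_0\varrho^{-1}\po_\vt,\qquad \po_r=d\,\po_\varrho .
\]
Hence $\mathfrak e=0$ in $Q$. The transport equations give $u,v,\po_1u,\po_1v\in L^q$, and then $\mathfrak e=0$ gives $\po_2v\in L^q$. Finally, let $x_2\to0$ in formula \eqref{trform} for $v$. Since $v|_\Sh$ vanishes at the origin and $\po_2p=0$ on $\Wl$, the gradient bound in Lemma \ref{lem-A} and dominated convergence show that $v=0$ on $\Wl$. This proves the claim.

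The case $\mu>0$ follows. If $\mu<0$, any two functions $f$ have a nontrivial linear combination for which $p(\mathbf 0)=0$, so the codimension is at most one.
\end{proof}

\begin{proposition}\label{prop-lin}
{\rm(i)} If $\mu>0$, then $\cL_V(s)$ is invertible, with $\|\cL_V(s)^{-1}\|\lesssim1$, for $\Re s>0$ and all real $V$ near $V_0$.

{\rm(ii)} If $\mu<0$, then $\cO(s)\Pi_{V_0}\cL_{V_0}(s)=0$, and $\cL_{V_0}(s)$ has a left inverse that is holomorphic in $\Re s>0$ and has norm $\lesssim1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-red} and Proposition \ref{prop-apriori}, $\|\dot W\|_X\lesssim\|\cL_V(s)\dot W\|_Y$. The codimension of the range is therefore independent of $(V,s)$, and (i) follows from Proposition \ref{prop-onto}.

Let $\mu<0$ and $\gv\ne0$. For $b>0$,
\[
\cO(s)\big(0,\,se^{-bsr}\gv\big)=\int_0^\infty\frac{(\varpi(y)+\varpi(-y))\cdot\gv}{\lambda(iy)+b}\,dy
\]
does not depend on $s$. By Lemma \ref{lem-nontr} and the injectivity of the Stieltjes transform, it is nonzero for some $b$. Thus there is a holomorphic $\ff_*(s)\in Y$ with $\|\ff_*(s)\|\lesssim1$ and $\cO(s)\Pi_{V_0}\ff_*(s)=1$. By Proposition \ref{prop-onto}, the map $(\dot W,\varsigma)\mapsto\cL_{V_0}(s)\dot W+\varsigma\ff_*(s)$ is a bijection from $X\times\C$ onto $Y$. Its inverse is holomorphic and has norm $\lesssim1$, since $\varsigma$ is recovered by applying $\cO(s)\Pi_{V_0}$. The first component of this inverse is the required left inverse.
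\end{proof}

\section{Instability of the Strong Shock}

\subsection{A causal nonlinear estimate}
This subsection applies to both arcs. For functions of time with values in a Banach space, set
\[
\|f\|_{j,t}=\sum_{i\le j}\ \sup_{t'\le t}e^{-t'}\|\po_t^if(t')\| .
\]
Fix an integer $N$ that is admissible in Proposition \ref{prop-lin} and in the bound for $\cO(s)$, and set $j_0=4(N+4)$. For an incoming flow with $h=U^--U_0^-$, let
\[
\dd(t)=\big\|(h,\po_{x_1}h)|_\Sh\big\|_{N+2,t},
\]
with the spatial norm of $B$. When $\mu<0$, define, for bounded functions $g(t,r)$ that vanish for $t\le0$,
\begin{equation}\label{I}
\cI g(t)=\int_\R\int_0^\infty\varpi(y)\cdot g\big(t-\lambda(iy)r,\,r\big)\,dr\,dy .
\end{equation}
This depends only on the values of $g$ up to time $t$, and $|\cI g(t)|\le Ct\|g\|_{L^\infty}$. By \eqref{O}, the Laplace transform of $\cI g$ is obtained by applying $\cO(s)$ to the Laplace transform in time of $(0,g)$.

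\begin{lemma}\label{lem-causal}
Let $W\in C^{j_0}((-\infty,T];X)$ solve $\cN(W;U^-)=0$. There are $\ve_1,C>0$, depending on $T$ and on a bound for $\|h\|_{C^{j_0}}$, such that, if $t\le T$ and $\|W\|_{j_0,t}+\dd(t)\le\ve_1$, then
\begin{equation}\label{causal}
\|W\|_{0,t}\le C\dd(t).
\end{equation}
If $\mu<0$, and $g$ denotes the $(p,\uu)$-components of $\po_{U^-}\cH\,h|_\Sh$, with the derivative taken at the background, then also
\begin{equation}\label{nlcon}
|\cI g(t)|\le C\dd(t)^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $R(s)$ be the inverse or the left inverse of $\cL_{V_0}(s)$. The kernel
\[
\mathsf k(t)=\frac1{2\pi i}\int_{\Re s=1/2}e^{st}(1+s)^{-N-2}R(s)\,ds
\]
vanishes for $t<0$ and is $O(e^{t/2})$. Extending $W$ to later times so that it vanishes for large $t$, and taking the Laplace transform, we find
\[
W=\mathsf k*(1+\po_t)^{N+2}\cL_{V_0}(\po_t)W,\qquad\text{so that}\quad
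\|W\|_{0,t}\le C\|\cL_{V_0}(\po_t)W\|_{N+2,t}.
\]
On $\Sh$, we have $h(t,y_1+Z_1,y_2)=h(t,\yy)+\po_{x_1}h(t,\yy)Z_1+O(Z_1^2)$. Taylor's formula for $\cN$ therefore gives
\begin{equation}\label{taylor}
\cL_{V_0}(\po_t)W=\big(0,\ \po_{U^-}\cH\,h|_\Sh\big)+\mathbf r,\qquad
\|\mathbf r\|_{N+2,t}\le C\big(\dd(t)+\|W\|_{N+4,t}\big)^2 .
\end{equation}
The Landau--Kolmogorov inequality on a half-line yields
\[
\|W\|_{N+4,t}^2\le C\|W\|_{0,t}^{3/2}\|W\|_{j_0,t}^{1/2}.
\]
Hence $\|W\|_{0,t}\le C\dd(t)+C\ve_1\|W\|_{0,t}$. This proves \eqref{causal} for small $\ve_1$, and then $\|\mathbf r\|_{N+2,t}\le C\dd(t)^{3/2}$.

If $\mu<0$, then $\cO(s)\Pi_{V_0}$ defines a causal convolution in the same way as $R(s)$. We apply it to \eqref{taylor}. It annihilates the left side and maps the first term on the right to $\cI g$. This gives \eqref{nlcon}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-strong}}
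We proceed in three steps.

\smallskip
{\bf 1.} \emph{The entropy spot.} Let $\gv\in\R^3$ consist of the $(p,\uu)$-components of $\po_{S^-}\cH$ at the background. For a fixed steady front, the jump relations give
\[
p-p^-=\rho^-(\uu^-\cdot\nnu)\,(\uu^--\uu)\cdot\nnu .
\]
A change of $S^-$ changes $\rho^-$ and leaves $(p^-,\uu^-)$ fixed, so $\gv\ne0$.

The map $(y,r)\mapsto(\lambda(iy)r,r)$ is a diffeomorphism of $\{y>0,r>0\}$ onto its image. By Lemma \ref{lem-nontr}, there are a narrow bump function $g_0\in C_c^\infty(\{t>t_-,\ r>0\})$ and times $t_+>t_->0$ such that $\cI(g_0\gv)(t_+)\ne0$. We may take $g_0$ in every Gevrey class. Set $\ell_j=(t_-/t_+)^j$, $\delta_j=\exp(-e^{1/\ell_j})$, and
\[
g_*(t,r)=\sum_{j\ge1}\delta_j\,g_0(t/\ell_j,r/\ell_j),\qquad h_*(r\ttau-t\uu_0^-)=g_*(t,r).
\]
Since $\uu_0^-\cdot\nnu>0$, this defines a compactly supported function $h_*$ with support in $\{\xx\cdot\nnu\le0\}$. It belongs to every Gevrey class, because $\ell^{-n}\le(n!)^{\epsilon}\exp(\epsilon\ell^{-1/\epsilon})$ for all $n$ and all $\epsilon>0$.

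Let $t_j=\ell_jt_+$. The terms of the series with index less than $j$ vanish for $t\le t_j$. By the homogeneity of \eqref{I},
\begin{equation}\label{lower}
\cI(g_*\gv)(t_j)=\delta_j\ell_j\,\cI(g_0\gv)(t_+)+O(\delta_{j+1}).
\end{equation}
For the flow \eqref{spot}, we have $g=\delta g_*\gv$ and $\dd(t_j)\le C|\delta|\delta_j\ell_j^{-j_0}$.

\smallskip
{\bf 2.} \emph{Proof of {\rm(i)}.} Suppose that a regular attached solution exists. Since $W=0$ for $t\le0$, we have $\|W\|_{j_0,t}\to0$ as $t\to0$. Thus Lemmas \ref{lem-equiv} and \ref{lem-causal} apply up to time $t_j$ for large $j$. From \eqref{nlcon} and \eqref{lower},
\[
\delta_j\ell_j\le C\big(\delta_j\ell_j^{-j_0}\big)^{3/2},
\]
with $C$ independent of $j$. This is false for large $j$.

\smallskip
{\bf 3.} \emph{Proof of {\rm(ii)}.} Suppose that attached solutions with $\cD_T\le K|\delta|$ exist along a sequence $\delta\to0$. Along a subsequence, $(U-U_0^+)/\delta$, extended by zero, and $\nabla\psi/\delta$ converge weakly-$*$ in $L^\infty$. By \eqref{weak} and the divergence theorem for the constant state,
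\[
\int_\Omega\big(\FF(U)-\FF(U_0^+)\big):\nabla_{t,\xx}\Phi=\int_\Gamma\Phi\cdot\big(\FF(U^-_\delta)-\FF(U_0^+)\big)\mathbf N .
\]
Up to $O(\delta^2)$, both sides are linear in $(U-U_0^+,\nabla\psi,\delta h_*)$. Dividing by $\delta$ and passing to the limit, we obtain a bounded function $P$ and a Lipschitz function $\phi$. They vanish for $t\le0$, $\phi(t,0)=0$, and
\[
\po_tP+A_1\po_1P+A_2\po_2P=0,\qquad v|_{\Wl}=0,\qquad P|_\Sh=\phi_t\bb_0+\phi_r\bb_1+g_*\gv
\]
for $t<T$, where the boundary values are weak normal traces.

Let $\chi(t)$ be smooth, equal to $1$ for $t\le T/2$, and supported in $\{t<T\}$. For real $s\ge1$, multiply the equations by $\chi(t)e^{-st}$ and integrate in time. We obtain a bounded weak solution of \eqref{ac} with $f=O(e^{-sT/2})$ and
\[
g(r)=\gv\int\chi(t)e^{-st}g_*(t,r)\,dt+O(re^{-sT/2}).
\]
Let $F(z)$ be the flux of this solution through $\Wl$. Since $v=0$ there, $F(z)$ is $\xi_2(z)$ times the Laplace transform of the wall pressure at $s\xi_1(z)$. Thus $F$ is odd, bounded, and holomorphic on $|\Re z|\le\omega$. For $z=\omega-iy$, \eqref{phase} gives $\Re\xxi(z)\cdot\xx\ge C^{-1}e^{|y|}|\xx|$ in all of $Q$. Integrating \eqref{div} over $Q$, we obtain \eqref{FE} for $\zeta=iy$, up to an error $O(e^{-sT/2})$ that is uniform in $y$. Now \eqref{RHcon} implies
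\[
\int_0^\infty e^{-st}\,\cI(\chi g_*\gv)(t)\,dt=O(e^{-sT/2})\qquad\text{as }s\to+\infty .
\]
By the support theorem for the Laplace transform, $\cI(g_*\gv)=0$ on $(0,T/2)$. This contradicts \eqref{lower}. \qed

\section{Stability of the Weak Shock}

In this section $\mu>0$. Part (ii) of Theorem \ref{thm-weak} follows from \eqref{causal}, once we note that $\po_tZ$ is controlled along with $W$. Indeed, the convolution formula in the proof of Lemma \ref{lem-causal} may be differentiated in time, and
$\|W\|_{N+5,t}^2\le C\|W\|_{0,t}\|W\|_{j_0,t}$,
so that $\|W\|_{1,T}\le C\|h\|_{C^{j_0}}$. It remains to construct the solution.

The problem is invariant under the dilations
\[
(t,\yy,Z)\mapsto(nt,n\yy,nZ),\qquad n>0 .
\]
They preserve $V$ and the left sides of \eqref{E1} and \eqref{E6}, and they divide the left sides of \eqref{E2}--\eqref{E5} by $n$. On $X$ and $Y$ they are uniformly bounded for $\frac12\le n\le2$, so their norms are at most $C(n+1/n)^N$. We denote by $\|\ff\|_{Y_n}$ the norm in $Y$ of the dilation of $\ff$ by $n$. A holomorphic function is called \emph{real} if it is real for real arguments.

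\subsection{Complex coefficients}
The following lemma is proved with analytic discs, as is the local version of Bochner's tube theorem.

\begin{lemma}\label{lem-cx}
There is $c_*>0$ such that $\cL_V(s)$ is invertible, with $\|\cL_V(s)^{-1}\|\lesssim1$, whenever $\Re s>0$, $|V-V_0|\le c_*$, and $|\Im V|\le c_*\Re s/|s|$.
\end{lemma}

\begin{proof}
By dilation and complex conjugation, we may assume that $s=ie^{-i\vt}$ with $0<\vt\le\frac\pi2$. For $\vt\ge1$, the claim follows from Proposition \ref{prop-lin} by perturbation. Let $\vt<1$. On the half-disc $\{|z|\le\frac12,\ \Im z\ge0\}$, and for $0\le\epsilon\le1$, define
\[
s(z)=i\exp\Big(-z-iz^2-i\big(\tfrac\vt2+\tfrac{\vt^2}4\big)\Big),\qquad
V^\epsilon(z)=\Re V+\frac{2\epsilon z}{\vt}\Im V .
\]
Then $s(i\vt/2)=s$, $V^1(i\vt/2)=V$, and $|V^\epsilon(z)-V_0|\le2c_*$. The angle
\[
\frac\pi2-\arg s(z)=\Im z+\Re z^2+\frac\vt2+\frac{\vt^2}4
\]
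lies in $[\frac\vt2,\frac98]$ and is at least $\frac14$ on the circular arc. On this arc, $\cL_{V^\epsilon(z)}(s(z))$ has a uniformly bounded inverse by perturbation, if $c_*$ is small. On the diameter, $V^\epsilon(z)$ is real, and the inverse is bounded by $C\vt^{-N}$.

Consider the set of $\epsilon$ for which the operator is invertible on the whole half-disc. It is open and contains $0$. For $\epsilon$ in this set, the maximum principle bounds the inverse by $C\vt^{-N}$ on the half-disc. Hence the set is also closed, and it contains $\epsilon=1$.
\end{proof}

\subsection{Functions of $\po_t$ in a complex sector}
For $0<\kappa\le1$, let
\[
\cC(\kappa,\tau)=\{t\in\C:\ |\Im t|<\kappa(\tau-\Re t)\},\qquad
\Sigma_\kappa=\{s:\ |\arg(s-\tfrac12)|\le\tfrac\pi2-\tfrac\kappa4\}.
\]
Let $R(s)$ be an operator-valued holomorphic function on $\Sigma_\kappa$ with $\|R(s)\|\le K|s|^N$. By rotating the ray of integration, we extend
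\[
\mathsf k_R(z)=\int_{1/2}^\infty e^{-sz}R(s)\,ds
\]
holomorphically to $|\arg z|\le\pi-\frac\kappa2$. Let $\mathcal G=\{|\arg(-z)|\le\frac\kappa2\}\cup\{|z|\le\frac{\kappa^2}4\}$. For $z\in\po\mathcal G$, the ray can be chosen so that $|\arg((s-\frac12)z)|\le\frac\pi2-\frac\kappa4$. This gives
\begin{equation}\label{kernel}
\|\mathsf k_R(z)\|\le CK\kappa^{-3N-3}e^{-\Re z/2}\qquad\text{on }\po\mathcal G .
\end{equation}
For a holomorphic function $f$ on $\cC(\kappa,\tau)$ with $\|f(t)\|\le e^{\Re t}$, define
\[
R(\po_t)f(t)=\frac1{2\pi i}\int_{\po\mathcal G}\mathsf k_R(z)f(t+z)\,dz,\qquad t\in\cC(\kappa,\tau-\kappa).
\]
This is well defined because $\mathcal G\subset\cC(\kappa,\kappa)$. It is holomorphic, and its norm is at most $CK\kappa^{-3N-3}e^{\Re t}$. It is real if $R$ and $f$ are real. For $R=I$, we have $\mathsf k_R=e^{-z/2}/z$, so that $R(\po_t)f=f$ by Cauchy's formula. Since $\mathsf k_{sR}=-\mathsf k_R'$, integration by parts gives $(sR)(\po_t)=\po_tR(\po_t)$.

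On $\Sigma_\kappa$, we have $\Re s\ge\kappa|s|/8$. By Lemma \ref{lem-cx} and Cauchy's estimates, $\cL_V(s)^{-1}$ and its first two derivatives in $V$ are bounded there by $C(|s|/\kappa)^N$, provided that
\begin{equation}\label{Vadm}
|V-V_0|\le c_*/2,\qquad|\Im V|\le c_*\kappa/16 .
\end{equation}
For such constant $V$, the two rules above show that $\cL_V(\po_t)\,\cL_V^{-1}(\po_t)f=f$.

\subsection{An approximate inverse of the linearized operator}
Let $\cN'$ denote the derivative of $\cN$ with respect to $W$.

\begin{lemma}\label{lem-par}
There are $m,N_1,n_*\ge1$ and $\ve_*>0$ such that the following holds for $n\ge n_*$, $\kappa=\kappa_n:=n^{-1/m}$, and $\tau\le0$. Let $W:\cC(\kappa,\tau)\to X$ be real and holomorphic. Let $U^-$ be real, holomorphic in $t\in\cC(\kappa,\tau)$ and $|\Im x_1|<\kappa$, and smooth in $x_2$. Assume that
\begin{equation}\label{hyp}
\sum_{j\le3}\|\po_t^jW(t)\|_X+\sum_{|j|\le4}\sup_\xx\big|\po_{t,\xx}^j(U^--U_0^-)(t,\xx)\big|\le\ve_*e^{\Re t}.
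\end{equation}
Then, for every real holomorphic $\ff$ on $\cC(\kappa,\tau)$ with $\|\ff(t)\|_{Y_n}\le e^{n\Re t}$, there is a real holomorphic $w:\cC(\kappa,\tau-3\kappa/n)\to X$ such that
\[
\sum_{j\le3}\|\po_t^jw(t)\|_X\le n^{N_1}e^{n\Re t},\qquad
\big\|\big(\cN'(W;U^-)w-\ff\big)(t)\big\|_{Y_n}\le n^{-\alpha/4}e^{(n+1)\Re t}.
\]
\end{lemma}

\begin{proof}
All exponents $N$ in this proof are independent of $m$.

{\bf 1.} \emph{Slow variation.} Since $V$ is real for real $t$, and $|\Im t|\le\kappa|\Re t|$, assumption \eqref{hyp} gives $|\Im V|+|\Im Z_1|\le C\ve_*\kappa$. For small $\ve_*$, the operator is thus well defined, and all values of $V$ satisfy \eqref{Vadm}.

We dilate by $n$ and keep the same notation. Now $\|\ff(t)\|_Y\le e^{\Re t}$ on $\cC(\kappa,n\tau)$. Set $\epsilon(t)=e^{\Re t/n}\le1$. Choose smooth functions $\chi_i(\yy)$ with $\sum\chi_i^2=1$, whose supports have diameter at most $Cn^{1/2}$ and bounded overlap, and whose derivatives are $O(n^{-1/2})$. Using $\chi\po_1f=\po_1(\chi f)-f\po_1\chi$ for the spaces $E'$ and $\mathcal Z'$, we see that, in both $X$ and $Y$,
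\begin{equation}\label{orth}
\sum_i\|\chi_if\|^2\le C\|f\|^2,\qquad
\Big\|\sum_if_i\Big\|^2\le C\sum_i\|f_i\|^2\quad\text{if }\operatorname{supp}f_i\subset\operatorname{supp}\chi_i .
\end{equation}
Fix a point $\yy_i\in\overline Q\cap\operatorname{supp}\chi_i$, and set $V_i(t)=V(t,\yy_i)$. The dilation multiplies the H\"older seminorm, the $L^q$ norm of a first derivative, and the seminorm of $B$ by the same factor $n^{-\alpha}$. It multiplies time derivatives by $n^{-1}$. Hence, on every unit disc meeting $\operatorname{supp}\chi_i$, the local norms satisfy
\begin{equation}\label{slow}
\|V-V_i\|_E+\|\po_tV\|_E+\|\po_t^2V\|_E+\|\po_2p\|_{L^q}\le Cn^{-\alpha/2}\epsilon(t).
\end{equation}

We compare $\cN'$ with the operator $\cL_{V_i(t)}(\po_t)$, whose coefficients are placed to the left of $\po_t$. Let $\dot V$ be the variation of $V$. For the first expression in \eqref{structure}, the difference of the two operators is
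\[
\po_1\big((H_1'(V)-H_1'(V_i))\dot V\big)+\big(K_1(V)-K_1(V_i)\big)\po_t\dot V+\big(K_1'(V)\dot V\big)\po_tV .
\]
By \eqref{slow} and the algebra property of $E$, this is small in $E'$. The second and third expressions are treated in the same way in $L^q$ and $B$. The third contains the additional term $\po_{x_1}U^-\,\dot Z_1$, whose coefficient is now $O(\epsilon(t)/n)$. Thus, for $\dot W$ supported in $\operatorname{supp}\chi_i$,
\begin{equation}\label{freeze}
\big\|\big(\cN'-\cL_{V_i(t)}(\po_t)\big)\dot W\big\|_Y\le Cn^{-\alpha/2}\epsilon(t)\sum_{j\le2}\|\po_t^j\dot W\|_X .
\end{equation}
For arbitrary $\dot W$, the same estimate holds with $V_0$ in place of $V_i$ and without the factor $n^{-\alpha/2}$.

{\bf 2.} \emph{The parametrix.} Define
\[
w_i(t)=\big[\cL_V^{-1}(\po_t)(\chi_i\ff)\big](t)\Big|_{V=V_i(t)} .
\]
When $\po_t$ falls on $V_i(t)$, it produces a factor that is bounded by the right side of \eqref{slow}. The symbols
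\[
R_i(V,s)=[\cL_V(s),\chi_i]\,\cL_V(s)^{-1}
\]
and their derivatives in $V$ are bounded by $Cn^{-1/2}(|s|/\kappa)^N$. Replacing $V_i(t)$ by $V_0$ in $R_i$ therefore produces an error with the factor $n^{-1/2}\epsilon(t)$. We sum over $i$ by means of \eqref{kernel}, \eqref{orth}, \eqref{freeze}, and Minkowski's inequality. This gives
\begin{equation}\label{par}
\cN'\sum_i\chi_iw_i=\ff+\ff^\flat+O\big(\kappa^{-N}n^{-\alpha/2}\epsilon(t)e^{\Re t}\big)\qquad\text{in }Y,
\end{equation}
where
\[
\ff^\flat=\sum_iR_i(V_0,\po_t)(\chi_i\ff),\qquad\|\ff^\flat(t)\|_Y\le C\kappa^{-N}n^{-1/2}e^{\Re t}.
\]

{\bf 3.} \emph{Correction.} The term $\ff^\flat$ lacks the factor $\epsilon(t)$, so we remove it by setting
\[
w=\sum_i\chi_iw_i-\cL_{V_0}^{-1}(\po_t)\ff^\flat\qquad\text{on }\cC(\kappa,n\tau-2\kappa).
\]
By the remark after \eqref{freeze}, $\cN'w-\ff$ has the same bound as the error in \eqref{par}. Fix $m>4N/\alpha$. For large $n$, this bound is at most $n^{-\alpha/4}\epsilon(t)e^{\Re t}$. Cauchy's estimates bound the time derivatives of $w$ on $\cC(\kappa,n\tau-3\kappa)$. Undoing the dilation proves the lemma.
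\end{proof}

\subsection{Proof of Theorem \ref{thm-weak}(i)}
Set $\sigma_0=1+\frac1m$, and let $1<\sigma<\sigma_0$ and $\ve=\|h\|_{\sigma,L}$. We translate time so that the final time $T$ becomes $-2$. Then $h$ is supported in $\{t\ge-T'\}$, where $T'=T+L+2$.

\smallskip
{\bf 1.} \emph{Holomorphic approximation of the data.} Let
\[
\check h(s,\xi,x_2)=\iint e^{-st-i\xi x_1}h\,dt\,dx_1 .
\]
Integration by parts gives, for $\Re s\ge0$, $\xi\in\R$, and some $b>0$,
\[
|\po_{x_2}^j\check h|\le C_j\ve\exp\big(T'\Re s-b(|s|+|\xi|)^{1/\sigma}\big).
\]
With $\Xi_n=n/\kappa_n=n^{\sigma_0}$ and $s_n=3n+i\Xi_n$, define
\[
h_n(t,\xx)=\frac1{4\pi^2i}\int_{-\Xi_n}^{\Xi_n}\int_{\bar s_n}^{s_n}e^{st+i\xi x_1}\check h\,ds\,d\xi,\qquad U_n^-=U_0^-+h_n .
\]
These functions are real and entire in $(t,x_1)$, and $h_n=0$ for $|x_2|\ge L$. Since $\sigma<\sigma_0$, we have $\Xi_n^{1/\sigma}/n\to\infty$. The inversion formula on the line $\Re s=3n$ then shows that $h_n\to h$, with all derivatives, on compact real sets.

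The difference $h_{n+1}-h_n$ is an integral over a set on which
\[
3n\le\Re s\le3n+3,\qquad|\Im s|,|\xi|\le\Xi_{n+1},\qquad|s|+|\xi|\ge\Xi_n .
\]
For large $n$, we have $\kappa_n\Xi_{n+1}\le2n-1$. If $t\in\cC(\kappa_n,0)$ and $|\Im x_1|<\kappa_n$, it follows that $|e^{st+i\xi x_1}|\le e^{(n+1)\Re t+2n}$. On this domain, and for $|j|\le4$, we obtain
\begin{equation}\label{hn}
|\po^j(h_{n+1}-h_n)|\le C\ve4^{-n}e^{(n+1)\Re t},\qquad|\po^jh_n|\le C(n)\,\ve e^{n\Re t}.
\end{equation}

\smallskip
{\bf 2.} \emph{The iteration.} Take $n_0\ge n_*$ so large that $\sum_{n\ge n_0}3\kappa_n/n\le1$. Set
\[
\tau_{n_0}=0,\qquad\tau_{n+1}=\tau_n-3\kappa_n/n,\qquad\cC_n=\cC(\kappa_n,\tau_n).
\]
Starting from $W_{n_0}=0$, we construct real holomorphic functions $W_n:\cC_n\to X$ such that $\ff_n=\cN(W_n;U_n^-)$ satisfies
\begin{equation}\label{ind}
\|\ff_n(t)\|_{Y_n}\le K\ve2^{-n}e^{n\Re t}\qquad\text{on }\cC_n .
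\end{equation}
Given $W_n$, we apply Lemma \ref{lem-par} to $\ff_n$ to obtain $w_n$, and set $W_{n+1}=W_n-w_n$. Then
\begin{equation}\label{wn}
\sum_{j\le3}\|\po_t^jw_n(t)\|_X\le n^{N_1}K\ve2^{-n}e^{n\Re t}\qquad\text{on }\cC_{n+1}.
\end{equation}
By \eqref{hn} and \eqref{wn}, assumption \eqref{hyp} holds at every step if $\ve$ is small in terms of $n_0$ and $K$.

The new residual $\ff_{n+1}$ is the sum of $\ff_n-\cN'(W_n;U_n^-)w_n$, the quadratic remainder in $w_n$, and the change caused by $h_{n+1}-h_n$. We have $\|\cdot\|_{Y_{n+1}}\le C\|\cdot\|_{Y_n}$ and $\|\cdot\|_{Y_{n+1}}\le Cn^N\|\cdot\|_Y$. Since $\Re t<0$, we obtain
\[
\|\ff_{n+1}(t)\|_{Y_{n+1}}\le C\Big(n^{-\alpha/4}K\ve2^{-n}+n^{N+2N_1}K^2\ve^24^{-n}+n^N\ve4^{-n}\Big)e^{(n+1)\Re t},
\]
with $C$ independent of $n$, $n_0$, $K$, and $\ve$. We make each of the three terms, including the factor $C$, at most $\frac16K\ve2^{-n}$. For the first term we enlarge $n_0$. For the third term, and for \eqref{ind} at $n=n_0$, we then choose $K$ large. For the second term we finally choose $\ve_0$ small. This proves \eqref{ind} for all $n\ge n_0$.

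\smallskip
{\bf 3.} \emph{The limit.} For real $t\le-2$, the disc of radius $\kappa_n/4$ about $t$ lies in $\cC_{n+1}$. By \eqref{wn} and Cauchy's estimates, $W_n$ converges on $(-\infty,-2]$, with all time derivatives, to a real function $W$ such that
\[
\|\po_t^jW(t)\|_X\le C_j\ve e^{t}\qquad\text{for all }j .
\]
Since $\|\ff_n\|_Y\le Cn^N\|\ff_n\|_{Y_n}\to0$, we have $\cN(W;U^-)=0$.

Return to the original time variable. Since $\dd(0)=0$, estimate \eqref{causal} shows that $W=0$ for $t\le0$. By Lemma \ref{lem-equiv}, $W$ defines a regular attached solution with the stated bound. Being close to the background, it is subsonic, and the entropy increases across its front. By \eqref{E2} and \eqref{E3}, the entropy is conserved behind the front. \qed

\section{Remarks on the Scope of the Results}

Theorem \ref{thm-weak} concerns an arbitrary but fixed time interval, and its existence part requires Gevrey data. We have not proved asymptotic stability, existence for data of finite smoothness, or uniqueness for a nonzero disturbance. Part (ii) shows, however, that all small regular solutions obey a linear bound. The critical shock, the sonic shock, and the weak supersonic shocks are not treated here.

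Theorem \ref{thm-strong} does not describe the flow that replaces the strong shock. Formally, $\cI g(t)$ determines the coefficient of an unbounded pressure term $r^\mu$ at the vertex. This suggests that the shock either detaches or switches to the weak branch near the vertex, according to the sign of this coefficient. A proof of this alternative remains open.

There is no conflict with the steady stability of the strong shock in \cite{CCF2}. In the steady problem, the mode $r^\mu$ decays at infinity and can be used there to keep the solution regular at the vertex. In the initial value problem, the far field is already determined by the data.

\appendix
\section{A Nonlocal Oblique Derivative Problem}

The role of the sign of $\mu$ below is the one known for obliquely reflected Brownian motion in a wedge \cite{VW}: a value can be prescribed at the vertex when $\mu>0$.

\begin{lemma}\label{lem-A}
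Let $f\in C_c^\infty(Q)$ be real. Let $\alpha<\mu_1<1$, with $\mu_1<\mu$ if $\mu>0$. Then problem \eqref{scalar} has a solution $p\in W^{1,q}$ that is smooth in $\overline Q\setminus\{\mathbf 0\}$ and satisfies $|\nabla p|\le C|\xx|^{\mu_1-1}$. If $\mu>0$, then $p(\mathbf 0)=0$.
\end{lemma}

\begin{proof}
The interior operator is $\mathcal M=d_0^2\po_1^2+\po_2^2-2M\po_1-1$, and $\cK$ has a positive kernel of mass at most one. Let $Q_R=Q\cap\{R^{-1}<\varrho<R\}$. We prescribe $p=0$ on the two arcs, and extend $p$ by zero to $\{\varrho<R^{-1}\}$ in the definition of $\cK p$.

If the term $\cK p$ is replaced by $\cK\bar p$ for a given $\bar p$, we have a standard mixed problem, which is solvable by Perron's method \cite{Lieb}. By the maximum principle, the map $\bar p\mapsto p$ is a contraction in the supremum norm with constant $c_2/(c_1+c_2)$. Its fixed point $p_R$ solves \eqref{scalar} in $Q_R$.

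The comparison principle holds for this problem. Indeed, if a function $w$ attains a positive maximum over $\overline Q\cap\{\varrho\le R\}$ at a point of $\Sh$ with $R^{-1}<\varrho<R$, then $w_\vt\ge0$, $w_\varrho=0$, and $w\ge\cK w$ there, so that $\mathcal Bw<0$. On $\Wl$, Hopf's lemma applies.

For small $b>0$, the function $w_1=e^{-bx_1}$ satisfies $\mathcal Mw_1<0$, $\po_2w_1=0$, and $\mathcal Bw_1\le(O(b)-c_1)w_1<0$. Hence $|p_R|\le Cw_1$, uniformly in $R$. By the Schauder estimates \cite{GT}, a subsequence converges to a solution $p$. It is smooth away from the origin, decays exponentially together with its gradient, and satisfies $|\nabla p|\le C/|\xx|$.

Let $\mu>0$. Choose $\mu_2\in(\mu_1,\mu)$ so close to $\mu_1$ that $\mu_2\tan(\mu_2\omega)<\mu_1\tan(\mu\omega)$, and set $w_2=\varrho^{\mu_1}\cos(\mu_2\vt)$. This function is positive, strictly superharmonic in the variable $x_1+id_0x_2$, and increasing in $x_1$. Thus $\mathcal Mw_2<0$. It is increasing along $\Sh$, so that $\cK w_2\le w_2$ and
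\[
\mathcal Bw_2\le\varrho^{\mu_1-1}\cos(\mu_2\omega)\big(\mu_2\tan(\mu_2\omega)-\mu_1\tan(\mu\omega)\big)<0 .
\]
Also $\po_2w_2=0$ on $\Wl$. Hence $|p|\le C\varrho^{\mu_1}$, and the scaled Schauder estimates give the gradient bound.

Let $\mu<0$. We regard the lower order terms as data, which are $O(\varrho^{-1})$ in $Q$ and $O(1)$ on $\Sh$. The principal part has the simple exponents $0$ and $\mu+j\pi/\omega$, $j\in\mathbb Z$, and none of them lies in $(0,1]$. By the asymptotic expansion at a corner \cite{Kon,MP}, the bounded solution $p$ is a constant plus $O(\varrho^{\mu_1})$, with the corresponding gradient bound.

In both cases $p\in W^{1,q}$, because $\mu_1>\alpha$.
\end{proof}

\section{The Linearized Shock Polar}

Let $m_-$ and $m_+$ be the normal velocities relative to the front on its upstream and downstream sides. The Rankine--Hugoniot conditions for a polytropic gas give \cite{CF}
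\begin{gather*}
p=p^-+\frac{2\rho^-}{\gamma+1}\big(m_-^2-(c^-)^2\big),\qquad \uu=\uu^--(m_--m_+)\nnu,\\
m_--m_+=\frac2{\gamma+1}\Big(m_--\frac{(c^-)^2}{m_-}\Big)=\frac2{\gamma+1}\Big(\frac{c^2}{m_+}-m_+\Big).
\end{gather*}
Displace the background front by $\frac{\gamma+1}2\phi(t,r)\nnu$. To first order, the normal changes by $-\frac{\gamma+1}2\phi_r\ttau$, and $m_-$ changes by $-\frac{\gamma+1}2(\phi_t+M_\tau\phi_r)$. Since $\rho^-m_-=m_+=M_\nu$, we obtain
\[
\dot p=-2M_\nu(\phi_t+M_\tau\phi_r),\qquad
\dot\uu=(1+k)(\phi_t+M_\tau\phi_r)\,\nnu+d^2M_\nu^{-1}\phi_r\,\ttau .
\]
This is \eqref{b}, and \eqref{b13} follows. Along the steady polar, the derivative of the flow angle with respect to the pressure is therefore
\[
\frac{kM_\tau^2-d_0^2}{2M^2M_\nu M_\tau}.
\]
It is positive on $\TS$ and negative on $\THa$ ({\it cf.} \cite[Appendix B]{CCF1}), and it has the sign of $\mu$.

It remains to prove \eqref{Lop} and \eqref{index}. A direct computation gives
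\[
\lv(\omega-\zeta)\cdot A(\nnu)P=-\sN p+\sT u_\nu-M_\nu\lambda u_\tau,
\]
where $\lambda=\lambda(\zeta)$ and
\[
\sN=\frac d{d_0}\sin\zeta,\qquad\sT=1+M_\tau\lambda=\frac d{d_0^2}(d+M_\tau\cos\zeta),\qquad\sT^2-\sN^2=d^2\lambda^2 .
\]
Inserting \eqref{b}, we find
\[
\Delta=\sN^2+2M_\nu\sN\sT+k\sT^2=(\sN+k_+\sT)(\sN+k_-\sT),\qquad k_\pm=M_\nu\pm\sqrt{M_\nu^2-k}.
\]
The numbers $k_\pm$ are real and positive, since the normal shock relations give
\[
M_\nu^2=\frac{\gamma-1+2k}{2\gamma-(\gamma-1)k},\qquad
M_\nu^2-k=\frac{(\gamma-1)(1-k)^2}{2\gamma-(\gamma-1)k}>0 .
\]
Define $\vt_\pm\in(0,\frac\pi2)$ by $\tan\vt_\pm=k_\pm M_\tau/d_0$. Each factor of $\Delta$ is a positive multiple of $\sin(\zeta+\vt_\pm)$ plus a positive constant. At a zero of this factor, $\sin(\zeta+\vt_\pm)$ is real and negative. Then either $\zeta$ is real, or $\Re\zeta+\vt_\pm\equiv\frac{3\pi}2$ modulo $2\pi$. In the strip $0\le\Re\zeta\le\pi$, the first case is excluded because $\sN\ge0$ and $\sT>0$ on $[0,\pi]$, and the second because $0<\Re\zeta+\vt_\pm<\frac{3\pi}2$. This proves \eqref{Lop}.

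For $\zeta=iy$ with $y>0$, each factor lies in the first quadrant, and its argument tends to $\frac\pi2-\vt_\pm$ as $y\to\infty$. Thus $\eta\omega=\pi-\vt_+-\vt_->0$. Since $k_+k_-=k$ and $k_++k_-=2M_\nu$,
\[
\tan\Big(\vt_++\vt_--\frac\pi2\Big)=\frac{kM_\tau^2-d_0^2}{2d_0M_\nu M_\tau}=\tan(\mu\omega).
\]
Hence $\eta\omega=\frac\pi2-\mu\omega$, which is \eqref{index}.

\begin{thebibliography}{99}

\bibitem{BCF} M. Bae, G.-Q. Chen and M. Feldman, \emph{Prandtl--Meyer reflection configurations, transonic shocks, and free boundary problems}, Mem. Amer. Math. Soc. \textbf{301} (2024), no.~1507.

\bibitem{BT} A. M. Blokhin and D. L. Tkachev, \emph{Stability of a supersonic flow about a wedge with weak shock wave}, Sb. Math. \textbf{200} (2009), 157--184.

\bibitem{BTB} A. M. Blokhin, D. L. Tkachev and L. O. Baldan, \emph{Study of the stability in the problem on flowing around a wedge. The case of strong wave}, J. Math. Anal. Appl. \textbf{319} (2006), 248--277.

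\bibitem{Bron} M. D. Bronshtein, \emph{The Cauchy problem for hyperbolic operators with characteristics of variable multiplicity}, Trudy Moskov. Mat. Obshch. \textbf{41} (1980), 83--99.

\bibitem{ChenSurvey} G.-Q. Chen, \emph{Supersonic flow onto solid wedges, multidimensional shock waves and free boundary problems}, Sci. China Math. \textbf{60} (2017), 1353--1370.

\bibitem{CCF1} G.-Q. Chen, J. Chen and M. Feldman, \emph{Transonic flows with shocks past curved wedges for the full Euler equations}, Discrete Contin. Dyn. Syst. \textbf{36} (2016), 4179--4211.

\bibitem{CCF2} G.-Q. Chen, J. Chen and M. Feldman, \emph{Stability and asymptotic behavior of transonic flows past wedges for the full Euler equations}, Interfaces Free Bound. \textbf{19} (2017), 591--626.

\bibitem{ChenFang} S. Chen and B. Fang, \emph{Stability of transonic shocks in supersonic flow past a wedge}, J. Differential Equations \textbf{233} (2007), 105--135.

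\bibitem{CF} R. Courant and K. O. Friedrichs, \emph{Supersonic Flow and Shock Waves}, Interscience, New York, 1948.

\bibitem{Elling} V. Elling, \emph{Weak-type bow shocks}, arXiv:2611.28698, 2026.

\bibitem{EL} V. Elling and T.-P. Liu, \emph{Supersonic flow onto a solid wedge}, Comm. Pure Appl. Math. \textbf{61} (2008), 1347--1448.

\bibitem{Fang} B. Fang, \emph{Stability of transonic shocks for the full Euler system in supersonic flow past a wedge}, Math. Methods Appl. Sci. \textbf{29} (2006), 1--26.

\bibitem{FXX} B. Fang, W. Xiang and F. Xiao, \emph{Persistence of the steady normal shock structure for the unsteady potential flow}, SIAM J. Math. Anal. \textbf{52} (2020), 6033--6104.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{Kon} V. A. Kondrat'ev, \emph{Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. \textbf{16} (1967), 209--292.

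\bibitem{Lai} G. Lai, \emph{Stability of oblique sonic shocks in steady supersonic potential flow past a wedge}, arXiv:2609.30666, 2026.

\bibitem{LXY} L. Li, G. Xu and H. Yin, \emph{On the instability problem of a 3-D transonic oblique shock wave}, Adv. Math. \textbf{282} (2015), 443--515.

\bibitem{Lieb} G. M. Lieberman, \emph{Mixed boundary value problems for elliptic and parabolic differential equations of second order}, J. Math. Anal. Appl. \textbf{113} (1986), 422--440.

\bibitem{Majda} A. Majda, \emph{The stability of multi-dimensional shock fronts} and \emph{The existence of multi-dimensional shock fronts}, Mem. Amer. Math. Soc., nos.~275 and 281, 1983.

\bibitem{Mal} G. D. Malyuzhinets, \emph{Excitation, reflection and emission of surface waves from a wedge with given face impedances}, Soviet Phys. Dokl. \textbf{3} (1958), 752--755.

\bibitem{MP} V. G. Maz'ya and B. A. Plamenevskii, \emph{Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary}, Math. Nachr. \textbf{81} (1978), 25--82.

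\bibitem{Neumann} J. von Neumann, \emph{Discussion on the existence and uniqueness or multiplicity of solutions of the aerodynamical equations}, Bull. Amer. Math. Soc. \textbf{47} (2010), 145--154.

\bibitem{Prandtl} L. Prandtl, \emph{Allgemeine \"Uberlegungen \"uber die Str\"omung zusammendr\"uckbarer Fl\"ussigkeiten}, Z. Angew. Math. Mech. \textbf{16} (1936), 129--142.

\bibitem{Teshukov} V. M. Teshukov, \emph{Stability of regular shock wave reflection}, J. Appl. Mech. Tech. Phys. \textbf{30} (1989), 189--196.

\bibitem{VW} S. R. S. Varadhan and R. J. Williams, \emph{Brownian motion in a wedge with oblique reflection}, Comm. Pure Appl. Math. \textbf{38} (1985), 405--443.

\bibitem{YinZhou} H. Yin and C. Zhou, \emph{On global transonic shocks for the steady supersonic Euler flows past sharp 2-D wedges}, J. Differential Equations \textbf{246} (2009), 4466--4496.

\end{thebibliography}

\end{document}
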